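# Uniform BV bounds and the Euler limit for the Boltzmann equation with wall, inflow and outflow boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The boundary condition for the compressible Euler equations must be read from a finer model of the gas. We derive it, for flows with shocks, from the hard sphere Boltzmann equation on the half line. The boundary is either a wall with Maxwell reflection or a surface emitting a Maxwellian of arbitrary Mach number. For data of small total variation, we prove BV bounds that are uniform in time and in the Knudsen number. The boundary may be characteristic, as it is at a wall and at Mach number one.

At a wall, the solutions converge to the unique small BV entropy solution of the full Euler system, whatever its pattern of interacting and reflected waves. For inflow and outflow, subsequences converge to small BV entropy solutions that satisfy the boundary condition selected by Knudsen layers.

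## 1. Introduction

Much of the behavior of a gas in a long tube is decided at its end, where shocks are reflected and where gas evaporates or condenses. The Euler equations do not say which condition holds there, and different dissipative models give different answers [JL, AMS].

Meng and Vasseur [MV] recently justified such a boundary condition for general small BV solutions. They treat the barotropic Navier–Stokes system with a subsonic outflow boundary, by a relative entropy method that does not bound the variation of the viscous solutions.

We consider the full Euler system and start from the Boltzmann equation, whose boundary conditions have a direct physical meaning. We bound the variation of the kinetic solutions themselves, with no restriction on the Mach number.

The main difficulty is that the boundary can be characteristic. At a wall, entropy waves do not leave the boundary. They form a thermal layer, which each reflected shock modifies and which emits sound in turn. At Mach number one, weak shocks can stay near the boundary for arbitrarily long times. In all cases we show that the total variation *in time* of the solution near the boundary is small.

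## 2. Precise statement of the results

We consider
$$\partial_tF+v_1\partial_xF=\varepsilon^{-1}\mathcal Q(F,F),\qquad t>0,\ x>0,\ v\in\mathbb R^3,\tag{2.1}$$
where $\mathcal Q$ is the symmetric hard sphere collision operator and $F$ is even in $v_2$ and in $v_3$. The moments of $F$ are
$$U=\int(1,v_1,|v|^2/2)F\,dv=\big(\rho,\rho u,\rho(u^2+3\theta)/2\big),$$
and $M_U$ is the Maxwellian with moments $U$. The Euler system and its entropy inequality are
$$U_t+\mathcal F(U)_x=0,\qquad \mathcal F(U)=\big(\rho u,\ \rho u^2+\rho\theta,\ \rho u(u^2+5\theta)/2\big),\tag{2.2}$$
$$\partial_t\big(\rho\log(\rho\theta^{-3/2})\big)+\partial_x\big(\rho u\log(\rho\theta^{-3/2})\big)\le0.\tag{2.3}$$

Fix a state $U_*$ with $\rho=\theta=1$ and velocity $u_*$, and put $M=M_{U_*}$. Its characteristic speeds are $\lambda_{1,3}=u_*\mp\sqrt{5/3}$ and $\lambda_2=u_*$. For $v_1>0$ we impose one of two conditions.

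**(W) Wall.** Here $u_*=0$, $0<\alpha\le1$, $Rv=(-v_1,v_2,v_3)$, and
$$F(t,0,v)=(1-\alpha)F(t,0,Rv)+\alpha\sqrt{2\pi}\,M(v)\int_{v_1'<0}|v_1'|F(t,0,v')\,dv'.$$

**(I) Inflow or outflow.** Here $u_*\in\mathbb R$ is arbitrary and $F(t,0,v)=M(v)$.

Let $H$ and $\mathcal V$ be the spaces $L^2(dv)$ and $L^2(\langle v\rangle dv)$ of functions with the above parity. Let $\|f\|_\infty=\sup\langle v\rangle^3|f|$, the supremum being over all variables. Given $F_0$, set
$$f_0(x)=M^{-1/2}(F_0(\varepsilon x)-M),\qquad f_1(x)=-v_1\partial_xf_0+M^{-1/2}\mathcal Q(F_0,F_0)(\varepsilon x),$$
$$[F_0]_\varepsilon=\|f_0\|_\infty+\sum_{n\ge0}\Big(\|\partial_xf_0\|_{L^2(n,n+1;\mathcal V)}+\|f_1\|_{L^2(n,n+1;H)}\Big).$$
We call $F_0$ *adapted* if it is nonnegative and satisfies the boundary condition.

Every small BV state $U^0$ is approximated by such data. Mollify $U^0$ at scale $\varepsilon$, interpolate to $U_*$ near $x=0$ at the same scale, and take the local Maxwellian. This gives adapted data whose moments tend to $U^0$, with
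$$[F_0^\varepsilon]_\varepsilon\le C\big(\sup|U^0-U_*|+\operatorname{TV}U^0\big).$$

**Theorem 2.1.** *Assume (W) or (I). There are $\delta_*,C>0$, depending only on $u_*$ and $\alpha$, such that the following holds for all $\varepsilon>0$. If $F_0^\varepsilon$ is adapted and $\delta_0:=[F_0^\varepsilon]_\varepsilon\le\delta_*$, then (2.1) has a global solution $F^\varepsilon=M+\sqrt Mf^\varepsilon\ge0$. It is unique among solutions small in $\|\cdot\|_\infty$, and for all $t\ge0$,*
$$\|f^\varepsilon(t)\|_\infty+\int_\varepsilon^\infty\|\partial_xf^\varepsilon(t)\|_H\,dx+\int_0^\infty\|\partial_tf^\varepsilon(t)\|_H\,dx\le C\delta_0,\tag{2.4}$$
$$\int_0^\infty\|M^{-1/2}(F^\varepsilon-M_{U^\varepsilon})(t)\|_H\,dx\le C\delta_0\,\varepsilon.\tag{2.5}$$

In the next two theorems, the data satisfy the hypotheses of Theorem 2.1 and their moments converge to $U^0$ in $L^1_{\rm loc}$.

**Theorem 2.2.** *Every sequence $\varepsilon\to0$ has a subsequence along which*
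$$M^{-1/2}(F^\varepsilon-M_U)\to0\quad\text{in }C([0,T];L^1_{\rm loc}([0,\infty);H))\text{ for all }T.$$
*The limit $U$ solves (2.2)–(2.3), with $U(0)=U^0$ and $\operatorname{TV}U(t)\le C\delta_*$. For a.e. $t$ there is a stationary solution $G$ of (2.1) with $\varepsilon=1$, satisfying the same boundary condition and $\|M^{-1/2}(G-M)\|_\infty\le C\delta_*$, such that*
$$\int v_1(1,v_1,|v|^2/2)\,G\,dv=\mathcal F(U(t,0+)).\tag{2.6}$$

Condition (2.6) is the kinetic form of the condition in [AMS]: the trace is joined to the boundary by a layer and possibly a standing discontinuity.

**Theorem 2.3.** *Assume (W), and let $U^0-U_\infty\in L^1$ for a constant state $U_\infty$ at rest. Then the whole family $F^\varepsilon$ converges. The limit is the unique small BV entropy solution with data $U^0$ and $u(t,0+)=0$.*

We do not prove uniqueness of the limit under (I). In the first mean free path $0<x<\varepsilon$, we bound $f^\varepsilon$ and $\partial_tf^\varepsilon$ but not $\partial_xf^\varepsilon$.

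## 3. Approximation of small BV solutions

Small BV solutions were constructed by Glimm [Gm]. Bianchini and Bressan [BB] obtained them as limits of artificial viscosity approximations, and Bianchini [Bi] as limits of Jin–Xin relaxation. Chen, Kang and Vasseur [CKV] treated the barotropic Navier–Stokes system.

For the Boltzmann equation, the Euler limit to smooth flows is due to Nishida [Ni] and Caflisch [Ca]. Yu [Yu] allowed non-interacting weak shocks. Riemann solutions were reached by Huang, Wang, Wang and Yang [HWWY], and recently by Choe, Kang and Kim [CKK].

### 3.1. With boundaries

Knudsen layers are classified in [BCN, CGS, UYY]. The Euler limits with a wall in [GHW, JLT] concern smooth solutions.

For viscous systems, Spinolo [Sp] proved uniform BV bounds for triangular $2\times2$ systems with noncharacteristic boundaries. Characteristic layers are analyzed in [BS], and inviscid solutions with the resulting boundary conditions are constructed in [AMS]. For isentropic flows, weak-BV stability with inflow or outflow is proved in [KMOV], and the outflow inviscid limit in [MV].

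### 3.2. Earlier ideas used here

The functionals of Sections 7 and 10 are nonlocal versions of the length, area and transversal functionals of [BB]. Lemma 4.1 is Kawashima's compensating function [Ka]. Lemma 4.2 follows the $L^2$–$L^\infty$ method of [Gu]. The auxiliary damping in Section 6 is the nudging device of data assimilation [AOT].

## 4. Local bounds

We rescale so that $\varepsilon=1$. With $V=v_1$, the equation becomes
$$f_t+Vf_x=Lf+\Gamma(f,f),\tag{4.1}$$
with a linear homogeneous boundary condition. We use the following classical facts [Gl, GPS].

- The operator $L=-\nu+K$ is symmetric, $\nu\sim\langle v\rangle$, and $K$ is bounded on $H$. The kernel of $K$ satisfies $\sup_v\|K(v,\cdot)\|_{L^2}<\infty$ and $\int|K(v,v')|\langle v'\rangle^{-3}dv'\le C\langle v\rangle^{-4}$.
- Let $P$ be the projection on $\mathcal N=\ker L=\operatorname{span}(1,v_1,|v|^2)\sqrt M$. Then $-\langle Lf,f\rangle\ge c\|P^\perp f\|_{\mathcal V}^2$ and $P\Gamma=0$.
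- We have $\|\Gamma(f,g)\|_{\mathcal V'}\le C\|f\|_{\mathcal V}\|g\|_{\mathcal V}$ and $\|\nu^{-1}\Gamma(f,g)\|_\infty\le C\|f\|_\infty\|g\|_\infty$. The gain part $\Gamma^+$ satisfies the same bounds, and $\Gamma^+(\sqrt M,\cdot)$ is bounded on $H$.

Note that $V:\mathcal V\to\mathcal V'$ is bounded and $\|f\|_{\mathcal V}\le C\|f\|_\infty$. The matrix $\Lambda=PVP$ has eigenvalues $\lambda_j$, with orthonormal eigenvectors $r_j$. We have $P^\perp Vr_j\ne0$, since $v_1r_j\neq\lambda_jr_j$.

If $k$ satisfies the boundary condition, then $\mathsf d^2:=-\langle Vk,k\rangle|_{x=0}$ satisfies
$$\mathsf d^2\ge c\int|v_1|\,|k-\varrho\sqrt M|^2dv,\tag{4.2}$$
where $\varrho=0$ under (I) and $\varrho=\sqrt{2\pi}\int_{v_1<0}|v_1|k\sqrt M\,dv$ under (W).

The next three lemmas are proved in the Appendix.

**Lemma 4.1.** *For $\xi\in\mathbb R$ there is a real quadratic form with $|\mathsf k_\xi(k)|\le C\|k\|_H^2$ such that solutions of $k_t+i\xi Vk=Lk+g$ satisfy*
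$$\frac d{dt}\mathsf k_\xi(k)+\frac{\xi^2}{1+\xi^2}|Pk|^2\le C\|P^\perp k\|_{\mathcal V}^2+\frac C{1+\xi^2}\|g\|_{\mathcal V'}^2.$$

**Lemma 4.2.** *Let $|\nabla\log\varpi(t,x)|$ be small. Suppose $(\partial_t+V\partial_x-L)k=g_1+g_2$ on $(-\infty,T)\times\mathbb R$ and $\|\varpi k\|_\infty<\infty$. Then*
$$\|\varpi k\|_\infty\le C\Big(\sup_Q\|\varpi k\|_{L^2(Q;H)}+\|\varpi\nu^{-1}g_1\|_\infty+\big\|\,\|\varpi g_2(t)\|_\infty\big\|_{L^2_t}\Big),$$
*where $Q$ ranges over unit squares. The same holds on $(0,T)\times\mathbb R_+$ with the boundary condition and $\varpi=1$, after adding $C\|k(0)\|_\infty$.*

Fix a smooth $\zeta_1(x)$, equal to $0$ for $x\le1/2$ and to $1$ for $x\ge1$. Put
$$\mathsf m(t)=\|f(t)\|_\infty+\sum_n\|(\zeta_1f_x,f_t)(t)\|_{L^2(n,n+1;H)}.$$

**Lemma 4.3.** *If $\mathsf m(t_0)$ is small, the solution extends uniquely to $J=[t_0,t_0+2]$, with $F\ge0$ and*
$$\sup_J\mathsf m+\sum_n\|(\zeta_1f_x,f_t)\|_{L^2(J\times(n,n+1);\mathcal V)}\le C\mathsf m(t_0).$$
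*For adapted data this applies at $t_0=0$, with $\mathsf m(0)\le\delta_0$.*

## 5. Main idea of the proof

### 5.1. The a priori estimate

Set $f(t)=f_0$ for $t<0$, and define
$$\mathsf M(T)=\sup_{t\le T}\Big(\|f(t)\|_\infty+\sum_n\|(\zeta_1f_x,f_t)\|_{L^2((t-1,t)\times(n,n+1);\mathcal V)}\Big).$$

**Proposition 5.1.** *There are $\delta,C_1>0$ such that, if $T\ge1$ and $\delta_0,\mathsf M(T)\le\delta$, then $\mathsf M(T)\le C_1\delta_0$. Moreover, for each $\ell>0$ there is $C_\ell$, independent of $T$, with*
$$\int_0^T\|f_t\|_{L^2((t-1,t)\times(0,\ell);\mathcal V)}\,dt\le C_\ell\,\delta_0.\tag{5.1}$$

### 5.2. Proof of the theorems

*Proof of Theorem 2.1.* Some $t_0\in(T-1,T)$ satisfies $\mathsf m(t_0)\le C\mathsf M(T)$. Lemma 4.3 then gives $\mathsf M(T+1)\le C\mathsf M(T)$. By Proposition 5.1 and induction on $T$, the solution is global and $\mathsf M+\mathsf m\le C\delta_0$. This proves (2.4).

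Write $M_U=M+\sqrt Mm$. Then $P(f-m)=0$ and
$$L(f-m)+\Gamma(f+m,f-m)=f_t+Vf_x,$$
so $\|f-m\|_{\mathcal V}\le C\|(f_t,f_x)\|_{\mathcal V}$. Integrate over $x>1$ and a unit time interval. Then use the bound on $f_t$ to pass to each fixed time, and the sup bound on $x<1$. Rescaling gives (2.5). ∎

*Proof of Theorem 2.2.* Helly's theorem and (2.4)–(2.5) give the convergence and (2.2).

Let $\Sigma(s)=s\log s-s+1$. In $x>0$ we have
$$\partial_t\int M\Sigma(F/M)\,dv+\partial_x\int v_1M\Sigma(F/M)\,dv\le0.$$
To justify this, apply the H-theorem to $F+\gamma M$; the error is $O(\gamma|\log\gamma|)$. Since $|\Sigma(s)-\Sigma(s')|\le C|s-s'|^{1/2}(1+s+s')$, the inequality passes to the limit. It gives (2.3), up to a combination of the conservation laws.

Take $\psi\in C_c^\infty(0,1)$ with integral one. With $F$ in microscopic variables, put
$$\mathsf j^\varepsilon(t)=\iint\psi(x)\,v_1(1,v_1,|v|^2/2)F(t/\varepsilon,x,v)\,dv\,dx.$$
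By (5.1), $\mathsf j^\varepsilon$ has uniformly bounded variation, so a subsequence converges pointwise. Testing the conservation laws with $\varphi(t,x)\int_0^{x/\varepsilon}\psi$ identifies the limit with $\mathcal F(U(t,0+))$ for a.e. $t$.

Again by (5.1), along a further subsequence and for a.e. $t$, we have $f_t(t/\varepsilon+\cdot)\to0$ in $L^2((-1,0)\times(0,\ell);\mathcal V)$ for every $\ell$. Fix such a $t$. The averages $g^\varepsilon=\int_{-1}^0f(t/\varepsilon+s)\,ds$ are bounded in $\|\cdot\|_\infty$, satisfy the boundary condition, and solve
$$Vg^\varepsilon_x=Lg^\varepsilon+\Gamma(g^\varepsilon,g^\varepsilon)+o(1).$$
Since $Vg^\varepsilon_x$ is bounded, a subsequence converges weakly in $v$ for every $x\geq0$. The weak form of $\Gamma(g,g)$ integrates $g\otimes g$ against a fixed kernel, so it passes to the limit. We obtain a stationary solution satisfying (2.6). ∎

*Proof of Theorem 2.3.* The wall carries no mass flux, so (2.6) gives $u(t,0+)=0$. The fluxes of energy and entropy then vanish at $x=0$ too. Hence the reflection of $U$, with $\rho,\theta$ even and $u$ odd, is an entropy solution on the line. It has small variation, and $U-U_\infty$ is Lipschitz in time with values in $L^1$.

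We apply [BG, Theorem 1.1]. It concerns strictly hyperbolic systems with a strictly convex entropy and with genuinely nonlinear or linearly degenerate fields. It states that every $L^1$-continuous entropy solution with values in the domain of the standard semigroup is a semigroup trajectory. That domain contains all $L^1$ perturbations with sufficiently small variation. The threshold is uniform in $U_\infty$ near $U_*$, by scaling $\rho$ and $\theta$. Thus all subsequences have the same limit. ∎

### 5.3. Main idea of the proof of Proposition 5.1

For the viscous Burgers equation, $u_t=-\mathcal Au_x$ with $\mathcal A=u-\partial_x$, and the derivatives of traveling waves are eigenfunctions of $\mathcal A$. In Section 6 we construct such a *speed operator* for (4.1). Its spectral projections split the derivatives of the solution into three families. The coupling between them vanishes on traveling waves (Section 8).

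The resulting scalar equations are nonlocal and have no maximum principle. In Section 7 we replace the absolute value by the $L^2$ norm over a wide window. Its integral decreases, up to interaction terms, wherever the local profile is not close to a slowly varying exponential.

At the boundary we first estimate $f_t$, which vanishes on stationary layers (Section 9). Incoming families carry their boundary sources out of the domain. The characteristic component of $f_t$ nearly vanishes at the boundary, and a logarithmic energy estimate absorbs its source in the dissipation. Section 10 closes the argument.

### 5.4. Choice of the constants

Let $\eta$ be the minimum of $1/32$ and the nonzero numbers $|\lambda_j|/16$. We choose small parameters in the following order:

1. $\beta$, with $\mu=\beta^4$ and $\mu'=\mu/8$;
2. $\iota$ and then $\iota'$, in Section 9;
3. $\kappa$, with $r_0=\eta\kappa$;
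4. $\delta$.

Constants $c,C$ depend only on $u_*$ and $\alpha$. Constants $C_\beta$ may also depend on $\beta$. Constants $C_*$ may depend on everything except $\delta,\delta_0,T$.

## 6. Construction of the wave decomposition

### 6.1. Weights and windows

Functions are defined on $(-\infty,T)\times\mathbb R$. Kinetic functions are measured in $\mathcal V$, and forcing terms in $\mathcal V'$. A positive weight $\varpi(t,x)$ is *slow* if both partial derivatives of $\log\varpi$ are bounded by $\mu/2$. We write $\|g\|_\varpi=\|\varpi g\|_{L^2}$. For $X=(t,x)$ and $0<r\le2\kappa$, the *window norm* is
$$\big(\|g\|^{(r)}_X\big)^2=\int_{-\infty}^0\int_{\mathbb R}e^{2rs}\operatorname{sech}(2ry)\,|g(t+s,x+y)|^2\,dy\,ds.$$
We abbreviate $\|g\|_X=\|g\|_X^{(\kappa)}$ and $\|g\|_{X,1}^2=\|g\|_X^2+\beta^{-1}\|g_x\|_X^2$.

A *multiplier* is an operator $m(\partial_t,\partial_x)$ whose symbol is bounded and holomorphic for $\operatorname{Re}z>-\mu$ and $|\operatorname{Im}\xi|<\mu$. By Paley–Wiener it is causal. It has norm at most $\sup|m|$ for the weights $e^{at+bx}$ with $a,|b|<\mu$. Its blocks between unit squares therefore decay exponentially, and Schur's test makes it bounded for all slow weights. In a window norm the bound is again $\sup|m|$, because that space is the Hilbert sum of the spaces with weights $e^{rs\pm ry}$.

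### 6.2. The speed operator

Set
$$\chi=(1-\partial_x^2/\beta^2)^{-3},\qquad\phi=(1-\partial_x^2/\beta)^{-1},$$
$$\Psi=PVL^{-1}P^\perp,\qquad B=-\Psi VP,\qquad\Pi=\chi(P+\Psi\partial_x).$$
Then $d_j=\langle Br_j,r_j\rangle>0$.

**Lemma 6.1.** *The inverse $\mathcal G$ of $\mathcal L=\partial_t+V\partial_x-L+\beta^2\chi\Pi$ is a multiplier from $\mathcal V'$ to $\mathcal V$. On $\mathcal N$, its symbol satisfies $\|\beta^2\mathcal G\|\le C$ and $\|\beta^2P^\perp\mathcal G\|\le C\beta$.*

*Proof.* For $\operatorname{Re}z\ge0$ and real $\xi$,
$$\operatorname{Re}\langle\mathcal Lk,k\rangle\ge\operatorname{Re}z\,\|k\|_H^2+c\big(\|P^\perp k\|^2_{\mathcal V}+\beta^2\chi^2|Pk|^2\big),$$
so the symbol is invertible. Let $g=\mathcal Lk$ and apply Lemma 4.1 to $e^{zt}k$. Since $\beta^2\chi^2+\xi^2/(1+\xi^2)\ge c\beta^2$, we get
$$\|P^\perp k\|^2_{\mathcal V}+\beta^2|Pk|^2\le C\big(|\langle g,k\rangle|+\|g\|_{\mathcal V'}^2\big).$$
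This gives $\|\mathcal G\|\le C\beta^{-2}$ and the two stated bounds. Moving $z$ or $\xi$ by $\mu$ changes $\mathcal L$ by $O(\beta^4)$, so a Neumann series extends them. ∎

For a coefficient $f$ with $\|f\|_\infty\le\delta$, define
$$\mathcal G_f=(1-2\mathcal G\Gamma(f,\cdot))^{-1}\mathcal G,\qquad\Phi=\beta^2\mathcal G_f\chi,\qquad\mathcal J=\phi\partial_x\mathcal M-2\chi\Psi\Gamma(f,\cdot),$$
$$\mathcal M=\beta^{-1}B\partial_x^2\Pi+\phi^{-1}\chi(\Psi V-\Lambda\Psi+B\Psi\partial_x)P^\perp,$$
$$\mathcal A=\Lambda-B\phi\partial_x+\mathcal J\Phi,\qquad\mathcal Z=\mathcal J\mathcal G_f-\chi\Psi.$$
These operators are causal and commute with simultaneous translations of $f$ and their argument. Both $\mathcal J$ and $\mathcal Z$ map $L^2$ into $H^2_x$.

Suppose $k_t+Vk_x=Lk+2\Gamma(f,k)+g$, with $k,g$ in a slowly weighted $L^2$ space. Then $\mathsf u=\Pi k$ satisfies
$$k=\Phi\mathsf u+\mathcal G_fg,\qquad\chi(PVk-\Psi k_t)=\mathcal A\mathsf u+\mathcal Zg,\qquad\mathsf u_t+\partial_x(\mathcal A\mathsf u+\mathcal Zg)=\chi Pg.\tag{6.1}$$
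The first identity follows by adding $\beta^2\chi\Pi k$ to the equation. For the second, $\Psi L=PVP^\perp$ gives
$$PVk-\Psi k_t=\Lambda Pk+\Psi Vk_x-\Psi(2\Gamma(f,k)+g),$$
and we substitute $\chi Pk=\mathsf u-\chi\Psi k_x$ and $1-\phi=-\beta^{-1}\phi\partial_x^2$. The third follows from the second and the conservation laws.

### 6.3. The three families

The symbol of $\mathcal M$ satisfies $|\mathcal Mk|\le C(\beta\|k\|+\|P^\perp k\|)$. By Lemma 6.1,
$$\mathcal A[0]=\Lambda-(B+O(\beta))\phi\partial_x,\qquad|\phi\partial_x|\le C\sqrt\beta.$$
We can therefore define the Riesz projections $P_j$ of $\mathcal A[f]$ by integrating its resolvent on fixed small circles around the $\lambda_j$. The resolvent is a multiplier for $f=0$, and is obtained by a Neumann series for general $f$.

Let $\mathcal T_j=r_j^TP_j$. Then $\mathcal T=(\mathcal T_j)_j$ is invertible, and $\mathcal T_j\mathcal A=\mathcal A_j\mathcal T_j$ with scalar operators $\mathcal A_j$. Perturbation of simple eigenvalues gives
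$$\mathcal A_j[0]=\lambda_j-(d_j+\mathcal B_j)\phi\partial_x,\qquad\mathcal T[0]=I+O(1)\phi\partial_x,\tag{6.2}$$
where $\mathcal B_j$ is a multiplier of size $O(\sqrt\beta)$.

**Lemma 6.2.** *Let $\mathcal X$ be $\mathcal A$, $\mathcal T$, $\mathcal A_j$, or a product of these. Then $\mathcal X[f]-\mathcal X[f']$ maps $L^2_\varpi$ into weighted $H^2_x$, with norm at most $C_\beta\|f-f'\|_\infty$. If $\varpi_1$, $\varpi_2$ and $\varpi_1\varpi_2$ are slow, then*
$$\sum_{l\le2}\|\partial_x^l(\mathcal X[f]-\mathcal X[f'])g\|_{\varpi_1\varpi_2}\le C_\beta\|f-f'\|_{\varpi_1}\|g\|_{\varpi_2}.\tag{6.3}$$
*The same estimate holds for $\mathcal Z$, with $\|\varpi_2\nu^{-1}g\|_\infty$ added to the last factor.*

*Proof.* We have $\mathcal G_f-\mathcal G_{f'}=2\mathcal G_f\Gamma(f-f',\mathcal G_{f'}\cdot)$, which gives the first bound for $\mathcal A$. For (6.3), put $f-f'$ in $L^2$ and the other factor in $L^\infty$.

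The $L^\infty$ bounds for $k=\Phi g$ and $k=\mathcal G_fg$ follow from Lemma 4.2. Terms containing $\chi$ go into $g_2$, and $\Gamma(f,k)$ is absorbed. Finiteness holds for bounded compactly supported $g$ by Duhamel's formula, and the bound for $\Phi$ extends by density. The estimates pass to products and, by the resolvent identity, to inverses and contour integrals. ∎

Taking $f'$ to be a backward translate of $f$, we get the same bound for commutators. For any constant $\sigma$,
$$\sum_{l\le2}\|\partial_x^l[\partial_t+\sigma\partial_x,\mathcal X]g\|_{\varpi_1\varpi_2}\le C_\beta\|f_t+\sigma f_x\|_{\varpi_1}\|g\|_{\varpi_2},\tag{6.4}$$
and likewise for $\partial_x$.

From now on we assume the hypotheses of Proposition 5.1. All operators have the coefficient $\tilde f=\zeta_1f$, extended by zero to $x<0$. We set
$$\mathsf v(X)=\|(\tilde f_t,\tilde f_x)\|_X^{(\kappa/2)}\le C_*\delta.$$

## 7. Estimates for one family

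Let $h$ take values in a real Hilbert space $\mathcal H$ and solve
$$h_t+\partial_x\mathcal A_jh=S,\tag{7.1}$$
where $h,h_x,S$ have finite window norms. In the window at $X$, with coordinates $(s,y)$, define
$$N=\|h\|_X,\qquad p=\frac{\langle h,h_y\rangle}{N^2},\qquad\sigma=\frac{\langle h,\mathcal A_jh\rangle}{N^2},\qquad a=h_y-ph,$$
$$\mathsf a=\|\phi a\|_{X,1},\qquad\mathsf b=\|(\mathcal A_j-\sigma)h\|_X,\qquad\mathsf q=\frac{\langle a,\mathcal A_jh\rangle}N.$$
If $N(X)=0$, then $h$ vanishes at all earlier times and there is nothing to estimate. We have $N_x=pN$, $|p|\le\kappa$ and $|\sigma-\lambda_j|\le C\sqrt\beta$. Differentiation gives
$$N_t+(\sigma N)_x=\mathsf q+\langle h,S\rangle/N.\tag{7.2}$$

We call $X$ *regular* if $\|h-e^{p'y+q's}\mathsf c\|_X\le\eta N/30$ for some $\mathsf c\in\mathcal H$ and $|p'|,|q'|\le\eta\kappa/8$. Let $I=0$ at regular points and $I=N$ elsewhere. With $m\in\mathbb Z_{\le0}\times\mathbb Z$ and $|m|=|m_1|+|m_2|$, put
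$$I^*(X)=\sum_me^{-\eta|m|/2}I(X+m/\kappa).$$

**Lemma 7.1.** *We have $\|h\|_X^{(r_0)}\le C_*(N+I^*)(X)$. If $x>0$ and we only estimate $h\mathbf 1_{x>1/\kappa}$, then only points with positive abscissa are needed in $I^*$.*

*Proof.* For a lattice step $|m|=1$, any window norm at rate $\kappa$ grows by at most a factor $e$. The norm of a slow exponential grows by at most $e^{\eta/8}$. Hence
$$N(X+m/\kappa)\le e^{\eta/4}N(X)+3I(X).$$
Iterate along monotone lattice paths, and use $\|h\|_X^{(r_0)}\le C\sum_m e^{-\eta|m|}N(X+m/\kappa)$. ∎

Fix $C_0\ge\|\mathcal A\|$ in the window norm, and define
$$\Theta_h=\inf_{|\sigma'|\le C_0}\|(\mathcal A_j-\sigma')h\|_{X,1},\qquad\mathsf s=\frac{\min(\kappa N,\|S\|_X)^2}N\le\|S\|_X.$$
Let $\mathcal D=\mathsf a^2/N$ on the set $\mathsf D=\{\mathsf a\ge K_*\mathsf vN\}$ and $\mathcal D=0$ elsewhere. Here $K_*$ is a large constant of type $C_*$.

**Proposition 7.2.** *Fix $t$ and $x_0\ge-\infty$ with $\int_{x_0}^\infty N\,dx<\infty$. Then*
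$$\int_{x_0}^\infty\Big(\mathsf q+\tfrac12|\mathsf q|+c\mathcal D+c\kappa^2I\Big)dx\le\int_{x_0}^\infty(C\mathsf s+C_*\mathsf v\Theta_h)\,dx+C_*\|\mathcal A_jh\|_{(t,x_0)}.$$
*The last term is absent if $x_0=-\infty$.*

*Proof.* We drop the index $j$ on $\lambda,d,\mathcal B$ and the index $X$ on norms. Put $\epsilon=\sqrt\beta$, $\mathsf R=\mathsf vN$ and $A=\phi a$.

**Step 1: comparison with an exponential.** With $\mathsf n=\kappa\tanh(2\kappa y)$, we have $\langle g_y,g\rangle=\langle\mathsf ng,g\rangle$. Since $a=A-\beta^{-1}A_{yy}$, integration by parts gives
$$|\langle a,g\rangle|\le2\mathsf a\|g\|_1,\qquad\langle a,A\rangle\ge\mathsf a^2/2,\qquad|\langle a,A_y\rangle|\le\kappa\mathsf a^2.$$
Also $\langle a,h\rangle=0$, and
$$(\phi h)_y=p\phi h+A,\qquad(1-p^2/\beta)\phi h=h+\beta^{-1}(A_y+pA).\tag{7.3}$$

Let $\bar f$ be the mean of $\tilde f$ in the window of rate $\kappa/2$. The Poincaré inequality for exponential weights gives $\|\tilde f-\bar f\|^{(\kappa/2)}\le C_*\mathsf v$. Set
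$$\mathcal R=\mathcal A_j[\tilde f]-\mathcal A_j[\bar f],\qquad\bar{\mathcal R}=\mathcal A_j[\bar f]-\mathcal A_j[0].$$
By (6.2),
$$J:=(\mathcal A_j-\lambda)h=-(d+\mathcal B)A-pd\,\phi h+(\bar{\mathcal R}-p\mathcal B\phi)h+\mathcal Rh.\tag{7.4}$$

Let $E$ be either $0$ or the orthogonal projection of $h$ on $e^{py+qs}\mathcal H$, with $|p|,|q|\le\eta\kappa/8$. Put $\Delta=\|h-E\|\le N$. A causal translation invariant operator $\mathcal S$ maps $E$ to a multiple of $E$. Therefore
$$\operatorname{dist}(\mathcal Sh,\mathbb Rh)\le2\|\mathcal S\|\Delta.$$
Since $a=(\partial_y-p)(h-E)$, we also have $|\langle a,E\rangle|=|\langle a,h-E\rangle|\le2\kappa\Delta^2$.

We have $\|E\|^{(\kappa/2)}\le CN$. Applying Lemma 6.2 separately to $E$ and to $h-E$ gives $\|\mathcal Rh\|_1\le C_*(\mathsf R+\delta\Delta)$. The operator $\bar{\mathcal R}-p\mathcal B\phi$ has norm at most $C\epsilon\kappa$ from $\|\cdot\|$ to $\|\cdot\|_1$. By (7.3), $|p\langle a,\phi h\rangle|\le C\kappa^2\beta^{-1}\mathsf a^2$. Inserting these bounds in (7.4), we obtain
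$$\begin{aligned}N\mathsf q&\le-\tfrac d4\mathsf a^2+C\epsilon\kappa^2\Delta^2+C_*\mathsf R^2,\\ \mathsf b&\le C\mathsf a+C\epsilon\kappa\Delta+C_*\mathsf R,\\ |\sigma-\lambda+dp|&\le C\mathsf a/N+C\epsilon\kappa.\end{aligned}\tag{7.5}$$

**Step 2: choice of $E$.** Let $\eta'=\eta/(16+16|\lambda|)$ and $\mathcal I=\kappa^2N\mathbf 1_{|p|>\eta'\kappa}$. We claim that $E$ can be chosen so that
$$\kappa^2\Delta^2\le C\mathsf a^2+CN(\mathcal I+\mathsf s)+C_*\mathsf R^2.\tag{7.6}$$
If $|p|>\eta'\kappa$ or $\|S\|\ge\kappa N$, take $E=0$. Otherwise consider
$$D:=h_s+\lambda h_y=S+(d+\mathcal B)(A_y+pA+p^2\phi h)-\partial_y(\bar{\mathcal R}+\mathcal R)h.$$
We have $\|D\|\le C(\mathsf a+\|S\|)+(C\kappa^2+C_*\delta)N$. Let $q'=\langle D,h\rangle/N^2$. If $|q'|>\eta\kappa/16$, then $\kappa N\le C(\mathsf a+\|S\|)$, and again $E=0$ works.

In the remaining case take $q=q'-\lambda p$. By Step 1,
$$\|D-q'h\|=\operatorname{dist}(D,\mathbb Rh)\le C(\mathsf a+\|S\|)+(C\kappa^2+C_*\delta)\Delta+C_*\mathsf R.$$
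Moreover,
$$(\partial_y-p)\phi h=A,\qquad(\partial_s-q)\phi h=\phi(D-q'h)-\lambda A.$$
The measure $e^{2py+2(q+\kappa)s}\operatorname{sech}(2\kappa y)\,dy\,ds$ has Poincaré constant at most $C/\kappa$. Applying this to $e^{-py-qs}\phi h$ and using (7.3) gives $\kappa\Delta\le C(\mathsf a+\|D-q'h\|)$. Absorbing the term in $\Delta$ proves (7.6).

**Step 3: pointwise bounds.** On $\mathsf D$, the terms in $\mathsf R$ are absorbed by $\mathsf a$. Outside $\mathsf D$, we use $\langle a,h\rangle=0$ to get
$$|\mathsf q|\le2\mathsf a\Theta_h/N\le2K_*\mathsf v\Theta_h.$$
There we also multiply the second line of (7.5) by $\mathsf b/N$ and use $\mathsf b\le\Theta_h$. Thus, everywhere,
$$\begin{aligned}\mathsf q&\le-c\mathcal D+C\epsilon(\mathcal I+\mathsf s)+C_*\mathsf v\Theta_h,\\ \mathsf b^2/N&\le C\mathcal D+C\epsilon^2(\mathcal I+\mathsf s)+C_*\mathsf v\Theta_h,\\ \kappa^2I&\le C(\mathcal D+\mathcal I+\mathsf s).\end{aligned}\tag{7.7}$$
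The last line follows from (7.6), since $\Delta>\eta N/30$ at irregular points and $\mathsf R\le C_*\delta N$.

**Step 4: a Hardy inequality.** Differentiating the weight gives $N^2\sigma_x=2\langle\mathsf nh,(\mathcal A_j-\sigma)h\rangle$, so $|\sigma_x|\le2\kappa\mathsf b/N$. Put
$$\psi_\pm=\big(\pm(\lambda-\sigma)-d\eta'\kappa/2\big)_+.$$
For a small $c_1$, the third line of (7.5) gives two cases.

- If $\mathsf a\ge c_1\kappa N$, then $N(\kappa^2+\psi_\pm^2)\le C\mathcal D$.
- If $\mathsf a<c_1\kappa N$, then $\psi_\pm>0$ implies $\pm p\ge\eta'\kappa/4$, and $\pm p>\eta'\kappa$ implies $\psi_\pm\ge d\eta'\kappa/4$.

Integrate $(N\psi_\pm^2)_x=pN\psi_\pm^2+2N\psi_\pm\partial_x\psi_\pm$ over $(x_0,\infty)$. The boundary term is at most $N|\sigma-\lambda|\le N|\sigma|\le\|\mathcal A_jh\|$, whether or not $\lambda=0$. By Cauchy–Schwarz,
$$\int\mathcal I\le C\int(\mathcal D+\mathsf b^2/N)+C_*\|\mathcal A_jh\|_{(t,x_0)}.$$
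Insert (7.7) and absorb the terms $\epsilon\mathcal I$. Since $\mathsf q+\frac12|\mathsf q|=\frac12\mathsf q+\mathsf q_+$, the proposition follows. ∎

**Corollary 7.3.** *If also $h=0$ for $t\le0$, then*
$$\sup_t\int_{x_0}^\infty N+\int_0^T\!\!\int_{x_0}^\infty(|\mathsf q|+I)\le C_*\int_0^T\!\!\int_{x_0}^\infty(\|S\|_X+\mathsf v\Theta_h)+C_*\int_0^T\|\mathcal A_jh\|_{(t,x_0)}.$$
*If $\lambda_j\ne0$ and $x_0=-\infty$, the right side also bounds $\int_0^T\|h\|^{(r_0)}_{(t,0)}dt$, up to a factor $C_*$.*

*Proof.* Integrate (7.2) and use Proposition 7.2. For the last assertion, test (7.2) with $\int_{-\infty}^xe^{-r_0|y|}dy$. Since $\sigma/\lambda_j\ge1/2$, this bounds $\iint e^{-r_0|x|}N$. Then cover the slow window by windows of rate $\kappa$. ∎

## 8. Estimates for interaction terms

### 8.1. Removing the Knudsen layer

Let $\zeta(x)$ increase smoothly from $0$ to $1$ on $[2,3]$, and let $\zeta_0(t)$ do so on $[0,1]$. Set
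$$k^t=\zeta_0\zeta f_t,\qquad k^x=\zeta_0\zeta f_x,\qquad W=\Pi k^t.$$
Extending $f_t$ by zero, define
$$\mathsf B(t)=\|f_t\|^{(r_0)}_{(t,0)},\qquad\mathfrak b=e^{-r_0|x|}\mathsf B,\qquad\mathfrak l=e^{-\kappa x/8},$$
$$\mathfrak e=\|\mathbf 1_{t<1}(f_t,\tilde f_x)\|^{(r_0)}_X+\delta_0e^{-r_0(t+|x|)},$$
$$\delta_w=\delta_0+\sup_t\|(f,f_t)\|_{L^2((t-1,t)\times(0,3);\mathcal V)}.$$
We have $\mathsf B,\delta_w\le C_*\delta$. By Lemma 4.3, $\sup_t\int\mathfrak e\,dx+\iint\mathfrak e\le C_*\delta_0$.

We write $g=O(e)$ if $\|g\|_X^{(r)}\le C_*e(X)$ for $x\ge0$ and $\kappa/2\le r\le2\kappa$. We write $O_1(e)$ if $g_x$ obeys the same bound.

**Lemma 8.1.** *There is $Y=\Pi k^x+O_1(\delta_w\mathfrak l)$, vanishing for $t\le0$, such that*
$$W+\mathcal AY=O_1(\mathfrak b+\mathfrak e),\qquad Y_t+\partial_x\mathcal AY=O(\mathfrak b+\mathfrak e),\tag{8.1}$$
$$k^t,\ \tilde f_t=-\Phi\mathcal AY+O(\mathfrak b+\mathfrak e),\qquad k^x,\ \tilde f_x=\Phi Y+O(\delta_w\mathfrak l+\mathfrak e).\tag{8.2}$$

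*Proof.* Put
$$\mathsf r=\partial_xk^t-\partial_tk^x=\zeta_0\zeta'f_t-\zeta_0'\zeta f_x=O(\mathfrak b+\mathfrak e),\qquad g^s=\zeta_0\zeta'(Lf+\Gamma(f,f)).$$
Then $k^x$ solves the linearized equation with forcing $g^s-\mathsf r$. Since $Pk^t=-PVk^x$, (6.1) gives
$$W=-\mathcal A\Pi k^x-\mathcal Zg^s+(\mathcal Z+\chi\Psi)\mathsf r,\qquad\partial_t\Pi k^x=W_x-\Pi\mathsf r.$$

Consider the weights $e^{as+bx}$ with $\kappa/4\le a\le\kappa/2$ and $\kappa/16\le b\le\kappa/4$. There the symbol of $\partial_x$ does not vanish. By (6.2), $\mathcal A[0]$ has an inverse bounded from $H_x^2$ to $H_x^1$, even if some $\lambda_j=0$. By Lemma 6.2 and a Neumann series, so does $\mathcal A$, and the inverses for these weights agree.

Set $G=\mathcal A^{-1}\mathcal Zg^s$ and $Y=\Pi k^x+G$. The weight with $b=\kappa/8$ gives $G=O_1(\delta_w\mathfrak l)$. Next,
$$G_t=\mathcal A^{-1}\big(\mathcal Zg^s_t+[\partial_t,\mathcal Z]g^s-[\partial_t,\mathcal A]G\big).$$
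Apart from a term containing $\zeta_0'$, we have $g^s_t=\zeta_0\zeta'(Lf_t+2\Gamma(f,f_t))$. For the commutators use (6.4) with $\varpi_1=e^{r_0(s-|x|)}$ and $\varpi_1\varpi_2=e^{\kappa s/2+\kappa x/8}$. We obtain $G_t=O(\mathfrak b+\mathfrak e)$, which proves (8.1).

The first identity in (6.1) now gives (8.2) for $k^t$, $k^x$ and $\tilde f_t$. For $\tilde f_x$, apply that identity also to $\zeta_0(\zeta_1-\zeta)f_x$, with coefficient $f\mathbf 1_{x>0}$. Its image under $\Pi$ is bounded by $f$ near the boundary, after moving the derivative onto $\chi$. Its forcing is bounded there by $f$ and $f_t$, using (4.1). ∎

### 8.2. Commutators

For $\mathcal X\in\{\mathcal T_j,\mathcal A_j\mathcal T_j\}$ and $g\in\{Y,W\}$, the relation $\mathcal A_j\mathcal X=\mathcal X\mathcal A$ gives
$$\partial_t(\mathcal Xg)+\partial_x\mathcal A_j(\mathcal Xg)=\mathcal C+\mathcal X(g_t+\partial_x\mathcal Ag).\tag{8.3}$$
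Here, for *every* constant $\sigma$,
$$\mathcal C=[\partial_t+\sigma\partial_x,\mathcal X]g+[\partial_x,\mathcal X](\mathcal A-\sigma)g.$$

Let $h_j=\mathcal T_jY$, and let $N_j,\sigma_j,\mathsf b_j,\mathsf q_j,I_j$ be its quantities from Section 7. Define $\Theta_Y$ and $\Theta_W$ like $\Theta_h$, with $\mathcal A$ in place of $\mathcal A_j$. Put
$$\mathsf N=\|Y\|_X,\qquad\Theta=\min_\sigma\|(\mathcal A-\sigma)Y\|_X,$$
$$\mathcal E=\delta_0+\int_0^T\!\!\int_0^\infty\Big(\mathsf N\Theta+\delta\sum_jI_j\Big)+\delta\int_0^T\mathsf B.\tag{8.4}$$
This is finite, since $\mathsf N+\int_0^\infty\mathsf N\,dx\le C_*\delta$.

**Lemma 8.2.** *We have $\iint(\|\mathcal C\|_X+\mathsf v\Theta_g)\le C_*\mathcal E$. The integral is over $x>0$ if $g=Y$, and over the whole line if $g=W$.*

*Proof.* Let $x\ge0$, and let $\sigma$ attain $\Theta$. Set $\Xi=\mathsf N\Theta+\delta\mathfrak b+\mathfrak e$. By (8.1),
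$$\Theta+|\sigma|\mathsf N+\Theta_Y+\Theta_W+\|W\|_X\le C_*\min(\delta,\ e^{r_0x}\mathsf B+\mathfrak e).\tag{8.5}$$
Thus $\delta\mathfrak l$ times the left side is at most $C_*\Xi$.

By (8.2), $k^t+\sigma k^x$ equals $-\Phi(\mathcal A-\sigma)Y$, up to $O(\mathfrak b+\mathfrak e+|\sigma|\delta\mathfrak l)$. Applying the smoothing operator $\Pi$ and using (8.1), we find
$$\|\tilde f_t+\sigma\tilde f_x\|_X+\Theta_Y+\Theta_W\le C_*(\Theta+\mathfrak b+\mathfrak e+|\sigma|\delta\mathfrak l).\tag{8.6}$$
Thus $\mathsf N$ times the left side is at most $C_*\Xi$.

We also have
$$\|\tilde f_x\|_X\le C_*(\mathsf N+\delta\mathfrak l+\mathfrak e),\qquad\|W\|_X\le C_*(\mathsf N+\mathfrak b+\mathfrak e),$$
$$\|(\mathcal A-\sigma)W\|_X\le C_*(\Theta+\mathfrak b+\mathfrak e).$$
Estimate (6.4), with two windows of rate $\kappa$, now gives $\|\mathcal C\|_X^{(2\kappa)}\le C_*\Xi$.

With $\sigma=0$ and two windows of rate $\kappa/2$, it also gives $\|\mathcal C\|_{(t,0)}\le C_*\delta(\mathsf B+\mathfrak e(t,0))$. Covering a window by lattice cells, we get
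$$\|\mathcal C\|_X\le C_*\sum_me^{-|m|}(\Xi\mathbf 1_{x>0})(X+m/\kappa)+Ce^{-\kappa x}\|\mathcal C\|_{(t,0)},$$
whose integral is at most $C_*\mathcal E$.

Next, (8.2) and Lemma 7.1 give
$$\mathsf v\le C_*\Big(\mathsf N+\sum_j(I_j\mathbf 1_{x>0})^*+\delta\mathfrak l+\mathfrak b+\mathfrak e\Big).$$
Multiply by $\Theta_g$. Use (8.6) for the first term and (8.5) for the others.

Finally let $x<0$ and $g=W$. Then $\mathsf v\le C_*\delta e^{-\kappa|x|/4}$, while $W$ and $W_x$ have window norms at most $C_*e^{r_0|x|}\mathsf B$. With $\sigma=0$, both terms are at most $C_*\delta\mathfrak b$. ∎

## 9. Estimates for boundary terms

Let $k=\zeta_0f_t$ on $x>0$. It satisfies the homogeneous boundary condition. We measure its size near the boundary by
$$\tau(t)^2=\int_{-\infty}^0\int_0^\infty e^{2\kappa s-2\mu'x}\|k(t+s,x)\|_{\mathcal V}^2\,dx\,ds.$$
By (6.1) and (8.3), $w_j=\mathcal T_jW$ solves (7.1) on the whole line, with source $S_j^{\rm int}+S_j^{\rm bd}$. Here
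$$S^{\rm bd}_j=\mathcal T_j(\chi P-\partial_x\mathcal Z)(\zeta'Vk),$$
and $S_j^{\rm int}$ consists of $\mathcal C$ and a term containing $\zeta_0'$. Lemma 8.2 gives
$$\iint\big(\|S_j^{\rm int}\|_X+\mathsf v\Theta_{w_j}\big)\le C_*\mathcal E.\tag{9.1}$$
The functions $S_j^{\rm bd}$ and $\partial_xS_j^{\rm bd}$ have norm at most $C_\beta\tau$ for the weight $e^{\kappa s+2\mu'|x|}$. Our aim is to prove $\int\tau\,dt\le C_*\mathcal E$.

### 9.1. Incoming families

Let $\lambda_j<0$. For the weight $e^{as+bx}$, the symbol of $\partial_t+\partial_x\mathcal A_j[0]$ has real part at least $-a+|\lambda_j|b-Cb^2$. We may therefore define
$$w_j^{\rm bd}=(\partial_t+\partial_x\mathcal A_j[0])^{-1}S_j^{\rm bd},\qquad\hat w_j=w_j-w_j^{\rm bd}.$$
The choices $(a,b)=(\kappa,\mu')$ and $(r_0,\kappa/8)$ give, for all $x$,
$$\|w_j^{\rm bd}\|_{e^{\kappa s+\mu'x}}\le C_\beta\tau,\qquad\|(w_j^{\rm bd},\partial_xw_j^{\rm bd})\|_X^{(\kappa/2)}\le C_*e^{-\kappa x/8}\mathsf B.\tag{9.2}$$
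Taking $a=-1$ and $b=-\mu'$ shows that $w_j^{\rm bd}$ also decays to the left on finite time intervals.

The function $\hat w_j$ solves (7.1) with source $S_j^{\rm int}-\partial_x(\mathcal A_j[\tilde f]-\mathcal A_j[0])w_j^{\rm bd}$. Since $\tilde f=0$ for $x<0$, (6.3) and (9.2) bound the new source by $C_*\delta\mathfrak b$. They bound $\mathsf v\|w_j^{\rm bd}\|_{X,1}$ in the same way.

Put $\mathsf Y(t)=\mathfrak e(t,0)+\sum_{\lambda_j<0}\|\hat w_j\|_{(t,0)}$. Corollary 7.3 yields
$$\sup_t\mathsf Y+\int_0^T\mathsf Y\,dt\le C_*\mathcal E.\tag{9.3}$$

### 9.2. A logarithmic energy estimate

If one speed vanishes, let $w_0$ be the corresponding $w_j$. Otherwise put $w_0=0$.

**Lemma 9.1.** *Let $\epsilon>0$. If $\iota,\iota',\kappa,\delta$ are small enough, in this order, then for every $t$ and every $|p|\le\kappa$,*
$$\tau(t)\le\epsilon\,\|\phi(\partial_x-p)w_0\|_{(t,0),1}+C_*\mathsf Y(t).$$

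*Proof.* In this proof $|g|^2=\int_{-\infty}^0e^{2\kappa s}\|g(t+s,x)\|^2ds$, and integrals are over $x>0$. Set
$$\varpi=(1+|x|)^{-\iota}e^{-\iota'|x|},\qquad\vartheta=\frac\iota{1+|x|}+\iota'\le2\iota.$$
Then $\varpi'=-\vartheta\varpi$ for $x>0$. Let $k_+,k_0,k_-$ be the components of $Pk$ with positive, zero and negative speed. Define
$$\mathcal R=\int\varpi\big(\vartheta|k_-|^2+\vartheta^2|k_0|^2\big)+\mathfrak e(t,0)^2.$$

**Step 1: energy.** We have
$$\langle Vk,k\rangle\ge c|k_+|^2-C|k_-|^2-C|k_0||P^\perp k|-C|P^\perp k|^2.$$
Use the energy identity with weight $e^{2\kappa s}\varpi$. The terms from the time weight and from $\Gamma$ are absorbed, because $\kappa,\delta\ll\iota'^2$. This gives
$$\int\varpi\|k(t)\|_H^2+|\mathsf d|^2+\int\varpi\big(|P^\perp k|^2+\vartheta^2|Pk|^2\big)\le C\mathcal R.\tag{9.4}$$

**Step 2: the macroscopic part varies slowly.** Extend $k$ to $k^\sharp$, by zero under (I) and by $k(t,-x,Rv)$ under (W). This adds a Dirac source at $x=0$, of size $C\mathsf d$ by (4.2).

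Apply Lemma 4.1 to the Fourier transform of $e^{\kappa s}\sqrt\varpi\,k^\sharp$, and integrate in $s$ and $\xi$. The Dirac source is admissible thanks to the factor $(1+\xi^2)^{-1}$. All terms on the right are bounded by (9.4). Splitting at $|\xi|=1$, we obtain
$$k^\sharp=\bar u+k',\qquad\bar u\in\mathcal N,\qquad\int_{\mathbb R}\varpi\big(|\bar u_x|^2+|k'|^2\big)\le C\mathcal R.\tag{9.5}$$

By (6.2), $\mathcal T[0]\Pi-P$ is $\partial_x$ times a multiplier. Hence $\mathcal T\Pi k^\sharp-Pk^\sharp$ is controlled by (9.5) and Lemma 6.2. The difference $\zeta k-k^\sharp$ is supported in $x\le3$. Using also (9.2), we get on $x>0$
$$(k_-,k_0)=\big((\hat w_j)_{\lambda_j<0},w_0\big)+e_1+e_2,\tag{9.6}$$
$$\int\varpi|e_1|^2\le C_\beta\mathcal R,\qquad\int e^{2\mu'x}|e_2|^2\le C_\beta\tau^2.$$

**Step 3: we claim $\tau^2\le C_\beta(\mathcal R+\mathsf Y^2)$.** By (9.5), $\tau^2\le C_\beta(\mathcal R+|\bar u(0)|^2)$. Under (I), $k^\sharp=0$ for $x<0$, so $|\bar u(0)|^2\le C\mathcal R$.

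Under (W), write $\bar u(0)=(a_1+a_2v_1+a_3|v|^2)\sqrt M$. The symmetry of $k^\sharp$ gives $|a_2|^2\le C\mathcal R$. For $1<v_1<2$, consider
$$\int k\,(v_2^2+v_3^2-2)\,e^{-(v_2^2+v_3^2)/4}\,dv_2\,dv_3.$$
This moment annihilates $\sqrt M$, so its boundary value is bounded by $\mathsf d$. It is transported with speed $v_1$, with a source bounded by (9.4). Its squared norm on $0<x<1$ is therefore at most $C\mathcal R$, which gives $|a_3|^2\le C\mathcal R$.

Finally, $r_1$ is proportional to $(v_1-|v|^2/\sqrt{15})\sqrt M$, so $\langle\sqrt M,r_1\rangle\neq0$. Using (9.5) and (9.6) on $(\ell,\ell+1)$, we get
$$|a_1|^2\le C_{\beta,\ell}(\mathcal R+\mathsf Y^2)+C_\beta e^{-2\mu'\ell}\tau^2.$$
Taking $\ell$ large, depending only on $\beta$, proves the claim.

**Step 4: the gain.** Let $\mathsf a_0=\|\phi(\partial_x-p)w_0\|_{(t,0),1}$. We have $|\phi w_0(0)|\le C_\beta\tau$. Integrating the first identity in (7.3) gives
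$$|\phi w_0(x)|^2\le C_\beta e^{4\kappa x}(\tau^2+x\,\mathsf a_0^2).$$
The choice of $\varpi$ ensures that
$$\int\varpi\vartheta^2(1+x)e^{4\kappa x}\,dx\le C\big(\iota+(\iota')^\iota\big).$$
Insert (9.6) in the definition of $\mathcal R$, and use the second identity in (7.3). With Step 3, we obtain
$$\mathcal R+\tau^2\le C_\beta\big(\iota+(\iota')^\iota\big)(\mathsf a_0^2+\mathcal R+\tau^2)+C_\beta\mathsf Y^2.$$
Choose $\iota$ small, and then $\iota'$. ∎

### 9.3. Variation in time near the boundary

**Proposition 9.2.** *We have*
$$\int_0^T\mathsf B\,dt+\sup_t\Big(\tau+\int_{\mathbb R}\|W\|_X\,dx\Big)\le C_*\mathcal E.$$

*Proof.* Suppose first that a speed vanishes. We apply Section 7 to $h=w_0$ on the whole line. Put $\tau_x=e^{-\kappa|x|}\tau$. The localization of $S^{\rm bd}$ gives
$$\|S^{\rm bd}\|_X\le C_\beta\tau_x,\qquad|\langle w_0,S^{\rm bd}\rangle_X|\le C_\beta\tau_x^2.$$
So $S^{\rm bd}$ contributes at most $C_\beta\min(\tau_x^2/N,\tau_x)$ to (7.2) and to $\mathsf s$.

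Lemma 9.1, with $p=p(X)$, gives $\tau_x\le\epsilon\,\mathsf a(X)+C_*e^{-\kappa|x|}\mathsf Y$. There are three cases.

- If $\tau_x>2\epsilon\mathsf a$, the contribution is at most $C_*e^{-\kappa|x|}\mathsf Y$.
- If $\tau_x\le2\epsilon\mathsf a$ and $X\in\mathsf D$, it is at most $C_\beta\epsilon^2\mathcal D$.
- If $\tau_x\le2\epsilon\mathsf a$ and $X\notin\mathsf D$, it is at most $C_*\mathsf v\tau_x\le C_*\delta\mathfrak b$.

The constants in front of $\mathcal D$ and $\mathsf s$ in Proposition 7.2 do not depend on $\kappa$. We can therefore fix $\epsilon$, depending only on $\beta$, so that the second case is absorbed. By (9.1) and (9.3),
$$\sup_t\int N\,dx+\iint I\le C_*\mathcal E.\tag{9.7}$$

Since $\mathsf a\le CN$, Lemma 9.1 also gives $\tau\le C_*(N(t,0)+\mathsf Y)$. The function $w_0\mathbf 1_{x<0}$ has norm at most $C_\beta\tau$ for the weight $e^{\kappa s+\mu'|x|}$. Hence, for $x<0$,
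$$N(t,x)\le C_*e^{-\kappa|x|}\big(N(t,0)+\mathsf Y\big).$$
Lemma 7.1 at $X=(t,x)$ now yields
$$\|w_0\|^{(r_0)}_{(t,0)}\le C_*e^{-\kappa|x|/2}\big(N(t,0)+\mathsf Y\big)+C_*e^{r_0|x|}I^*(X).$$
Average over a unit interval far enough to the left to absorb $N(t,0)$. With (9.7), we obtain
$$\int_0^T\big(\|w_0\|_{(t,0)}^{(r_0)}+\tau\big)dt+\sup_t\tau\le C_*\mathcal E.$$
If no speed vanishes, this follows directly from Lemma 9.1 and (9.3).

We now know that $\iint\|S_j^{\rm bd}\|_X\le C_*\mathcal E$. Corollary 7.3 therefore applies to every $w_j$ with $\lambda_j\ne0$. Finally, (6.1) gives
$$\mathsf B(t)\le C_*\Big(\sum_j\|w_j\|^{(r_0)}_{(t,0)}+\sum_{n\ge0}e^{-r_0n}\tau(t-n)+\mathfrak e(t,0)\Big),$$
and the proposition follows. ∎

## 10. Global-in-time estimates: proof of Proposition 5.1

All spatial integrals in this section are over $x>0$. Let $S_j$ and $S_j'$ be the sources in (8.3) for $h_j$ and $\mathcal A_jh_j$. Define
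$$\mathsf e(t)=\sum_j\Big(\int\big(\|S_j\|_X+\|S_j'\|_X\big)dx+\|\mathcal A_jh_j\|_{(t,0)}\Big)+\int\mathsf v\Theta_Y\,dx.$$
By (8.1), Lemma 8.2 and Proposition 9.2, $\int_0^T\mathsf e\le C_*\mathcal E$. Corollary 7.3 with $x_0=0$ gives
$$\sup_t\int N_j+\iint(|\mathsf q_j|+I_j)\le C_*\mathcal E.\tag{10.1}$$

### 10.1. Waves of different families

Let $\lambda_i>\lambda_j$ and $Q=\iint_{0<x<x'}N_i(x)N_j(x')$. We have $\sigma_i-\sigma_j\ge c$ and $\int(N_i+N_j)\le C_*\delta$. By (7.2),
$$Q'\le-c\int N_iN_j+C_*\delta\Big(\mathsf e+\int(|\mathsf q_i|+|\mathsf q_j|)\Big).$$
Since $Q(0)=0$ and $Q\ge0$,
$$\iint N_iN_j\le C_*\delta\mathcal E.\tag{10.2}$$

### 10.2. Waves of the same family

Consider the antisymmetric function of two space-time points
$$\mathbf w(X_1,X_2)=h_j(X_1)(\mathcal A_jh_j)(X_2)-(\mathcal A_jh_j)(X_1)h_j(X_2).$$
Let $\mathbf N(t,x,x')$ be its norm over the product of the windows at $(t,x)$ and $(t,x')$. Then $\mathbf N(t,x,x)=\sqrt2\,N_j\mathsf b_j$.

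Freeze $(t,x')$. Then $\mathbf w$ is a function of $X_1$ with values in the window space at $(t,x')$, and it solves (7.1). Its error terms in Proposition 7.2 add up to at most $C_*N_j(t,x')\,\mathsf e(t)$.

An antisymmetric tensor has distance at least $1/\sqrt2$ times its norm from every tensor of rank one. For $|x-x'|\le1$, the two window norms differ by at most $e^\kappa$. Hence $(t,x)$ is irregular for $\mathbf w$ whenever $|x-x'|\le1$ and $\mathbf N>0$.

The derivative $\partial_t\mathbf N$ has one contribution from each window. By symmetry their integrals are equal. Applying (7.2) and Proposition 7.2 for each $x'$ gives
$$\frac d{dt}\iint\mathbf N\,dx\,dx'\le-c\kappa^2\iint_{|x-x'|\le1}\mathbf N\,dx\,dx'+C_*\delta\,\mathsf e.$$
It follows that
$$\iint N_j\mathsf b_j\le C_*\delta\mathcal E.\tag{10.3}$$

### 10.3. Conclusion

At each point, choose $j$ with $N_j$ largest and take $\sigma=\sigma_j$ in the definition of $\Theta$. This gives
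$$\mathsf N\Theta\le C\sum_jN_j\mathsf b_j+C\sum_{i\ne j}N_iN_j.$$
Now (8.4), (10.1)–(10.3) and Proposition 9.2 imply $\mathcal E\le\delta_0+C_*\delta\mathcal E$. We fix $\delta$ so that $\mathcal E\le2\delta_0$. Proposition 9.2 then gives (5.1).

Near the boundary, write $f(t)=f_0+\int_0^tf_t$. Proposition 9.2 gives $\delta_w\le C_*\delta_0$. This bounds the amplitude of the Knudsen layer, without any need to construct it.

By (6.1), (8.2), (10.1) and Proposition 9.2,
$$\sup_t\int\|(\tilde f_x,f_t)\|_X\,dx\le C_*\delta_0.$$
Integrating $f_x$ from the boundary, we find that $f$ has $L^2$ norm at most $C_*\delta_0$ on every unit square. Lemma 4.2 gives
$$\|f\|_\infty\le C_*\delta_0+C\delta\|f\|_\infty.$$
Thus $\mathsf M(T)\le C_1\delta_0$, with $C_1$ independent of $T$. ∎

## Appendix. Proofs of the local bounds

*Proof of Lemma 4.1.* Let $\mathsf u=Pk$, $m=PVP^\perp k$ and $B^0=PVP^\perp VP$. The diagonal entries of $B^0$ in the basis $(r_j)$ are positive. Taking moments gives
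$$\mathsf u_t+i\xi\Lambda\mathsf u=-i\xi m+Pg,\qquad m_t+i\xi B^0\mathsf u=O\big((1+|\xi|)\|P^\perp k\|+\|g\|\big).$$
Let $\mathsf S_{ij}=B^0_{ij}/(\lambda_i-\lambda_j)$ for $i\neq j$, and $\mathsf S_{jj}=0$. The time derivative of $\operatorname{Re}\langle m+\mathsf S\mathsf u,i\xi\mathsf u\rangle$ is $-\xi^2\sum_jB^0_{jj}|\mathsf u_j|^2$, plus terms containing $P^\perp k$ or $g$. Multiply by $C/(1+\xi^2)$ and use Young's inequality. ∎

*Proof of Lemma 4.2.* Integrate $\partial_t+V\partial_x+\nu$ along backward characteristics. The factor $e^{-\nu s}$ absorbs the variation of $\varpi$. The kernel bounds give
$$\langle v\rangle^3|Kk|\le\gamma\sup_v\langle v\rangle^3|k|+C_\gamma\|k\|_H$$
for every $\gamma>0$. So it suffices to estimate $\sup\varpi\|k(t,x)\|_H$.

Use the same formula again, now with $|Kk|\le C\|k\|_H$. Velocities $|v|>\ell$ and travel times $s\notin[1/\ell,\ell]$ contribute $o(1)\|\varpi k\|_\infty$ as $\ell\to\infty$. In the remaining part, Cauchy–Schwarz and the change of variable $v_1\mapsto x-v_1s$ give $C_\ell\sup_Q\|\varpi k\|_{L^2(Q;H)}$.

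On the half line, a characteristic meets the boundary at most once. For its specular continuation we use $|x-v_1s|$. The diffuse part is an average over characteristics that do not meet the boundary again, and it is estimated in the same way. ∎

*Proof of Lemma 4.3.* There is at most one reflection, so Duhamel's formula and Gronwall's lemma solve the linear problem with
$$\|k(t)\|_\infty\le Ce^{C(t-t_0)}\big(\|k(t_0)\|_\infty+\|\nu^{-1}g\|_\infty\big).$$
A contraction gives $f$.

Suppose $k$ solves $k_t+Vk_x=Lk+\Gamma(f+f',k)+g$ with the boundary condition, where $\|f\|_\infty$ and $\|f'\|_\infty$ are small. In $L^2(e^{-2r|x-n|}dx)$, with $r$ small and fixed, (4.2) gives
$$\frac d{dt}\|k\|_H^2+c\|k\|_{\mathcal V}^2\le C\|k\|_H^2+2\langle g,k\rangle.$$
Apply this to difference quotients of $f$ in $t$. At $t=0$ they are bounded by $f_1$: the function $f-f_0$ satisfies the boundary condition and has forcing $f_1$. Apply it also to $\zeta_1$ times difference quotients in $x$. Their forcing is compactly supported, and is bounded through $Vf_x=-f_t+Lf+\Gamma(f,f)$. Summing over $n$ gives the stated estimate.

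Finally, $f^-=M^{-1/2}\max(-F,0)$ satisfies
$$(\partial_t+V\partial_x+\nu/2)f^-\le2\Gamma^+(\sqrt M+|f|,f^-).$$
The boundary operator is a positive contraction for the measure $|v_1|dv$. The same energy estimate therefore gives $f^-=0$. ∎
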